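\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\abs}[1]{{|{#1}|}}
\newcommand{\ru}[1]{{\lceil{#1}\rceil}}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
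\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Minimal log discrepancies on a fixed threefold via arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By counting dimensions in spaces of arcs, we give a short proof of Kawakita's theorem that the minimal log discrepancies on a fixed threefold satisfy the ACC\@. The argument also applies to a fixed isolated $\bQ$-Gorenstein singularity of any dimension.
\end{abstract}

\maketitle

\section{Introduction}
The ascending chain condition (ACC) for minimal log discrepancies is one of the two conjectures to which Shokurov \cite{Sh04} reduced the termination of flips. It concerns boundaries whose coefficients lie in a set $I$ with the descending chain condition (DCC), and we write $\Delta\in I$ for such a boundary. Kawakita established the conjecture on smooth threefolds \cite{K21}, \cite{Ksm} and then on every fixed threefold \cite{Kfix}. Our aim is a short proof of the latter result which does not rely on the former.

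\begin{theorem}[{\cite[theorem~1.1]{Kfix}}]\label{thm:main}
Let $X$ be a normal threefold and let $I$ be a DCC set of positive real numbers. As $\eta$ runs over the scheme-theoretic points of $X$ and $(X,\Delta)$ runs over the pairs with $\Delta\in I$, the values $\mld_\eta(X,\Delta)$ form an ACC set.
\end{theorem}

The dimension three serves only to reach a model with isolated singularities. We deduce the theorem from the following result, which holds in all dimensions. For an $\bR$-ideal $\fa=\prod_j\fa_j^{r_j}$ on a germ with maximal ideal $\fm$, we put $\fa_{[l]}=\prod_j(\fa_j+\fm^l)^{r_j}$.

\begin{theorem}\label{thm:germ}
Let $x\in X$ be the germ of a normal $\bQ$-Gorenstein variety of dimension at least two which is smooth outside $x$, and let $I$ be a DCC set of positive real numbers. Then the values $\mld_x(X,\fa)$ for the $\bR$-ideals $\fa$ with exponents in $I$ form an ACC set. Moreover, there is a positive integer $l$ such that for all these $\fa$,
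\begin{enumerate}
\item\label{itm:adic}
$\mld_x(X,\fa)=\mld_x(X,\fa_{[l]})$, and
\item\label{itm:bound}
some divisor $E$ with $a_E(X)\le l$ computes $\mld_x(X,\fa)$.
\end{enumerate}
\end{theorem}

The two items are the uniform $\fm$-adic semi-continuity and the boundedness conjectured by Musta\c{t}\u{a} and Nakamura. Their relation to the ACC was worked out in \cite{MN18} and \cite[theorem~4.6]{K21}. We know of no earlier proof of Theorem~\ref{thm:germ} beyond dimension three, even for smooth $X$. The analogue for log canonical thresholds on smooth varieties is due to de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM10}. Amongst recent preprints, Chen and Lin \cite{CL} treat the ACC on bounded families of threefolds, and Landi \cite{La} treats the other conjecture in Shokurov's reduction, the lower semi-continuity. We use none of these results.

The proof in \cite{Kfix} rests on generic limits, the ACC for canonical thresholds, the classification of threefold divisorial contractions and the theorem on smooth threefolds. All four are avoided here. Apart from resolution of singularities, Theorem~\ref{thm:germ} needs only the description of minimal log discrepancies by arcs \cite{EMY03}, \cite{EM09} and weak toroidalisation \cite{AK00}, \cite{ADK13}.

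Let us outline the argument. The core is Theorem~\ref{thm:linear}, on contact loci in affine space over $R=k[[s]]$. For a single ideal with exponent $r$, it says that if the locus of contact order at least $m$ has codimension at most $rm-h$ for some $m$, then this happens for some $m$ bounded linearly in $h$. Because the equations may involve $s$, one can fix one coordinate of an arc and obtain a problem of the same kind in one variable fewer. We take the smallest ball $\beta+s^dR^n$ that contains a component of the contact locus, rescale it and slice it in this manner. Induction on $n$ bounds $m$ linearly in $h+d$. If $d$ is small compared with $h$, then we are done. If not, then $m/d$ is bounded, so only a Taylor polynomial of bounded degree matters on the ball. Such polynomials form a finite-dimensional family, which is handled by toroidalisation and the semi-continuity of fibre dimension. An isolated singularity causes no further difficulty, since Hensel's lemma divides its arcs into copies of $R^n$.

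\section{Preliminaries}
The ground field $k$ is algebraically closed of characteristic zero, germs are taken at closed points, and $\bN$ contains zero. Our reference for singularities and minimal models is \cite{KM98}.

In a \textit{pair} $(X,\Delta)$, the variety $X$ is normal, $\Delta$ is an effective $\bR$-divisor and $K_X+\Delta$ is $\bR$-Cartier. A prime divisor $E$ on a normal birational model $\pi\colon Y\to X$ has \textit{log discrepancy} $a_E(X,\Delta)=1+\ord_E(K_Y-\pi^*(K_X+\Delta))$. An \textit{$\bR$-ideal} is a formal product $\fa=\prod_{j=1}^e\fa_j^{r_j}$ of non-zero coherent ideal sheaves with positive real exponents. For $\bQ$-Gorenstein $X$, we put $a_E(X)=a_E(X,0)$ and
\[
a_E(X,\fa)=a_E(X)-\sum_jr_j\ord_E\fa_j.
\]

The \textit{minimal log discrepancy} $\mld_\eta$ is the infimum of the log discrepancies of the divisors whose centre is the closure $Z$ of $\{\eta\}$. If $Z$ has codimension at least two, then either the infimum is a non-negative minimum or it is $-\infty$. A divisor with centre $Z$ \textit{computes} $\mld_\eta$ if it attains the minimum in the first case, and if it has negative log discrepancy in the second. When $\mld_\eta(X,\Delta)\ge0$, a general closed point $x$ of $Z$ satisfies
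\begin{equation}\label{eqn:closed}
\mld_x(X,\Delta)=\mld_\eta(X,\Delta)+\dim Z
\end{equation}
by \cite[section~2]{Am99}. Minimal log discrepancies are invariant under \'etale morphisms.

We take the DCC set $I$ to be non-empty, so that it has a positive minimum. The set $I_+$ of all finite sums of elements of $I$, including zero, again satisfies the DCC\@. So does every linear combination of finitely many DCC sets with fixed non-negative coefficients.

\section{Reduction to truncation on a germ}
In this section we derive both theorems in the introduction from the next statement.

\begin{theorem}\label{thm:truncation}
Let $x\in X$ and $I$ be as in Theorem~\textup{\ref{thm:germ}} and fix $e\in\bN$. Then there is a positive integer $l$ such that $\mld_x(X,\fa)=\mld_x(X,\fa_{[l]})$ for every $\fa=\prod_{j=1}^e\fa_j^{r_j}$ with all $r_j\in I$.
\end{theorem}

The first implication is standard. Compare \cite{MN18} and \cite[section~4]{K21}.

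\begin{lemma}\label{lem:germ}
Theorem~\textup{\ref{thm:truncation}} implies Theorem~\textup{\ref{thm:germ}}.
\end{lemma}

\begin{proof}
Discard the factors of $\fa$ that are trivial at $x$, and let $e$ be the number of those that remain. Fix a divisor $F$ with centre $x$. If $e\min I>a_F(X)$, then $a_F(X,\fa)\le a_F(X,\fa_{[l]})<0$ for all $l$, so both minimal log discrepancies are $-\infty$ and $F$ computes them. Thus we may bound $e$. Theorem~\ref{thm:truncation} then gives (\ref{itm:adic}), which persists when $l$ is increased.

For fixed $e$ and $l$, the tuples $(\fa_j+\fm^l)_j$ occur in one family over an affine space, obtained by listing generators modulo $\fm^l$. Given a smooth locally closed subvariety $B$ of this space, take a log resolution of $X\times B$, the universal ideals and $\fm$. Over a dense open subset of $B$, its fibres are log resolutions and its relative canonical divisor restricts to theirs. By noetherian induction, there is a finite set $A$ such that every $(X,\fa_{[l]}\fm)$ has a log resolution on which all divisors $E$ over $x$ have $a_E(X)\in A$.

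Since $X$ is smooth and $\fa_{[l]}$ is trivial outside $x$, one of these divisors $E$ computes $\mld_x(X,\fa_{[l]})$. It also computes $\mld_x(X,\fa)$, by (\ref{itm:adic}) and the inequality $a_E(X,\fa)\le a_E(X,\fa_{[l]})$. This gives (\ref{itm:bound}) after $l$ is increased. It also shows that $\mld_x(X,\fa)$, if finite, lies in the ACC set $A-I_+$.
\end{proof}

As in \cite[section~3]{Kfix}, we pass from a threefold to a terminal model. That paper controls the coefficients by a dlt modification and a bound on Cartier indices on log terminal varieties. We use linear algebra instead, in the manner of Mumford's numerical pull-back on surfaces.

\begin{lemma}\label{lem:coeff}
Let $\pi\colon Y\to X$ be a projective resolution of a normal affine threefold. For a pair $(X,\Delta)$ with $\Delta\in I$, write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$. Then the coefficients of $\Delta_Y$ lie in a DCC set of real numbers which depends only on $\pi$ and $I$.
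\end{lemma}

\begin{proof}
Let $E_1,\ldots,E_p$ be the exceptional prime divisors. Let $C_i$ be a general hyperplane section of $E_i$ if $\pi(E_i)$ is a point, and a general fibre of $E_i\to\pi(E_i)$ otherwise. Since $C_i$ moves in $E_i$ without fixed components, $(D\cdot C_i)\in\bN$ for every prime divisor $D\neq E_i$. In particular, the matrix $P$ with entries $P_{ij}=-(E_j\cdot C_i)$ is non-positive off the diagonal.

Because $X$ is affine and $\pi$ is birational, the negative of an ample divisor on $Y$ is linearly equivalent to an effective divisor. The exceptional part $\sum_j\alpha_jE_j$ of the latter has negative degree on every $C_i$. Hence all entries of $P\alpha$ are positive, and so are those of $\alpha$. It follows that $Pv\ge0$ implies $v\ge0$ for $v\in\bR^p$. Otherwise, for some $t>0$ the vector $v+t\alpha$ would be non-negative with a zero entry, and the corresponding entry of $P(v+t\alpha)$ would be both non-positive and positive. Therefore $P$ is invertible and $P^{-1}$ has non-negative entries.

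Write $\Delta_Y=\pi_*^{-1}\Delta+\sum_jb_jE_j$. Intersecting $K_Y+\Delta_Y$ with $C_i$, we find
\[
(Pb)_i=(K_Y\cdot C_i)+(\pi_*^{-1}\Delta\cdot C_i)\in(K_Y\cdot C_i)+I_+.
\]
It remains to apply $P^{-1}$.
\end{proof}

\begin{lemma}\label{lem:main}
Theorem~\textup{\ref{thm:germ}} implies Theorem~\textup{\ref{thm:main}}.
\end{lemma}

\begin{proof}
By a finite open covering we may assume $X$ to be affine. Take $Y$ as in Lemma~\ref{lem:coeff}. The $K_Y$-MMP over $X$ \cite{Mo88}, \cite{KM98} ends with a projective birational morphism $\mu\colon X'\to X$ such that $X'$ is $\bQ$-factorial and terminal and $K_{X'}$ is $\mu$-nef. Write $K_{X'}+\Delta'=\mu^*(K_X+\Delta)$. As $-\Delta'$ is $\mu$-nef and $\mu_*\Delta'$ is effective, $\Delta'$ is effective by the negativity lemma \cite[lemma~3.39]{KM98}. It is the push-forward of $\Delta_Y$, so $\Delta'\in I'$ for a fixed DCC set $I'$ of positive real numbers.

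The points $\eta$ of codimension at most one clearly contribute an ACC set, and the value $-\infty$ is harmless. In the other cases $\mld_\eta(X,\Delta)$ is attained by a divisor, and it equals $\mld_{\eta'}(X',\Delta')$ at the generic point $\eta'$ of the centre in $X'$ of that divisor. By (\ref{eqn:closed}), it is enough to prove the ACC for $\mld_x(X',\Delta')$ at closed points $x$.

The terminal threefold $X'$ has finitely many singular points. If $\rho K_{X'}$ is Cartier for a positive integer $\rho$, then $\rho D$ is Cartier for every $\bQ$-Cartier Weil divisor $D$ on $X'$ \cite[lemma~5.1]{Ka88}. Thus for $\Delta'=\sum_j\delta_jD_j$, we have $\mld_x(X',\Delta')=\mld_x(X',\fa)$ with $\fa=\prod_j\sO_{X'}(-\rho D_j)^{\delta_j/\rho}$. The exponents lie in $\rho^{-1}I'$, and Theorem~\ref{thm:germ} applies at each singular point.

At a smooth point $x$, take a divisor $E$ computing $\mld_x(X',\fa)$ and a positive integer $N$ not less than any $\ord_E\fa_j$. Replacing $\fa$ by $\fa_{[N]}$ does not change the minimal log discrepancy. Under an \'etale morphism from $x\in X'$ to $o\in\bA^3$, the $\bR$-ideal $\fa_{[N]}$ is the pull-back of an $\bR$-ideal with the same exponents. Hence Theorem~\ref{thm:germ} for the single germ $o\in\bA^3$ covers all the smooth points.
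\end{proof}

\section{Formulation by arcs}
Put $R=k[[s]]$ and $R_M=R/s^MR$. We regard $R_M$ as an affine space of dimension $M$ over $k$. For variables $y=(y_1,\ldots,y_n)$, put $R\langle y\rangle=k[y][[s]]$. An element of this ring can be evaluated at any point of $R^n$. For $m\in\bN^e$ and $r\in I^e$, we write $\abs{m}=\max_jm_j$ and $r\cdot m=\sum_jr_jm_j$.

\begin{definition}
Let $\fa=(\fa_1,\ldots,\fa_e)$ be a tuple of ideals in $R\langle y\rangle$, which may be zero. Its \textit{contact locus} of order $m\in\bN^e$ is
\[
\Cont(\fa,m)=\{z\in R^n\mid\ord_sf(z)\ge m_j\ \textrm{for all $j$ and all $f\in\fa_j$}\}.
\]
For $M\ge\abs{m}$, this is the inverse image of a closed subset $\Cont(\fa,m)_M$ of $R_M^n$. Its irreducible components and its codimension are defined through this subset and do not depend on $M$. The empty set has infinite codimension. Given $r\in I^e$, we define the \textit{excess}
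\[
\ex(\fa,m)=r\cdot m-\codim\Cont(\fa,m).
\]
\end{definition}

\begin{theorem}\label{thm:linear}
Fix $n\ge0$, $e\ge1$ and a DCC set $I$ of positive real numbers. There is a constant $C>0$ with the following property. Let $r\in I^e$, let $\fa$ be an $e$-tuple of ideals in $R\langle y_1,\ldots,y_n\rangle$ and let $h\ge0$ be real. If $\ex(\fa,m)\ge h$ for some $m\in\bN^e$, then $\ex(\fa,m')\ge h$ for some $m'\in\bN^e$ with $\abs{m'}\le C(h+1)$.
\end{theorem}

For negative $h$ one can simply take $m'=0$, since $\ex(\fa,0)=0$. The proof of the theorem occupies the last two sections. In the present one we show that it implies Theorem~\ref{thm:truncation}.

Let $x\in X\subset\bA^N$ be an affine representative of the germ, of dimension $n$ and smooth outside $x$, such that $\rho K_X$ is Cartier for a positive integer $\rho$. The Jacobian ideal $\fj$ in $\sO_X$ is generated by the minors of size $N-n$ of the Jacobian matrix of the equations of $X$. The ideal $\fn$ is defined by writing the image of $(\bigwedge^n\Omega_X)^{\otimes\rho}\to\sO_X(\rho K_X)$ as $\fn\sO_X(\rho K_X)$. Both are trivial outside $x$.

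An \textit{arc} on $X$ is an element of $X(R)$. For $\tau=(d,\kappa,q)\in\bN^3$ with $d\ge1$, let $X_\tau$ be the set of arcs along which $\fm$, $\fj$, $\fn$ have orders $d$, $\kappa$, $q$ respectively. For an $\bR$-ideal $\fa=\prod_{j=1}^e\fa_j^{r_j}$, let $X_\tau(\fa,m)$ be the subset on which each $\fa_j$ has order at least $m_j$. If $Z$ is one of these sets, then its image $Z_M$ in the jet scheme $X(R_M)$ is constructible, and $nM-\dim Z_M$ is constant for large $M$. This constant is the codimension of $Z$ \cite[section~5]{EM09}.

\begin{theorem}[{\cite{EMY03}, \cite[theorem~7.4, remark~7.5]{EM09}}]\label{thm:EM}
One has
\[
\mld_x(X,\fa)=\inf_{\tau,m}\Bigl(\codim X_\tau(\fa,m)-r\cdot m-\frac{q}{\rho}\Bigr).
\]
\end{theorem}

The loci in \cite{EM09} are not subdivided according to $\kappa$ and $d$, but the codimension of each is the least codimension of its pieces. For $\kappa$ this is the definition. For $d$, note that $d\le\kappa$ if $x$ is singular, whilst the arcs with $\ord\fm\ge d$ have codimension $nd$ if $x$ is smooth.

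We need the following well-known form of Hensel's lemma. Compare \cite[lemma~4.1]{DL99}.

\begin{lemma}\label{lem:ball}
Let $\gamma$ be an arc on $X$ along which $\fj$ has order $\kappa$, and let $t>\kappa$ be an integer. After a permutation of the coordinates of $\bA^N$, there exists $\psi\in R\langle y_1,\ldots,y_n\rangle^{N-n}$ such that $y\mapsto\gamma+s^t(y,\psi(y))$ is a bijection from $R^n$ to the set of arcs on $X$ congruent to $\gamma$ modulo $s^t$.
\end{lemma}

\begin{proof}
Choose polynomials $f=(f_1,\ldots,f_{N-n})$ vanishing on $X$ whose Jacobian matrix at $\gamma$ has the form $(J_1,J_2)$, with $J_2$ square and $\ord_s\det J_2=\kappa$. The entries of $J_2^{-1}J_1$ lie in $R$ by Cramer's rule, and those of $s^tJ_2^{-1}$ lie in $sR$. By Taylor expansion, the equation $f(\gamma+s^t(y,v))=0$ takes the form
\[
v=-J_2^{-1}J_1y-s^tJ_2^{-1}Q(y,v)
\]
for a vector $Q$ of polynomials over $R$. Iteration yields a unique solution $v=\psi$ over $R\langle y\rangle$, and likewise a unique solution for each value of $y$ in $R^n$.

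We have obtained a morphism from the integral scheme $\Spec R\langle y\rangle$ to the scheme $(f=0)$. Its image contains the image of the generic point of $\gamma$. At that point $(f=0)$ is smooth of dimension $n$, so $X$ is the only component through it. Hence the morphism factors through $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:truncation}} from Theorem~\textup{\ref{thm:linear}}]
We may assume that $e\ge1$. Choose a positive integer $g$ with $\fm^g\subset\fj\cap\fn$. Let $C$ be the constant for $n$, $e$, $I$ and put $l=\ru{C(n(g+1)+2)}$.

Take $\tau=(d,\kappa,q)$ with $X_\tau\neq\emptyset$ and put $t=gd+1$. Then $d$, $\kappa$ and $q$ are less than $t$, so $X_\tau$ is the full inverse image of its image $V$ in $X(R_t)$. Lemma~\ref{lem:ball} identifies the arcs over a point $v\in V$ with $R^n$, and their truncations modulo $s^{t+M}$ with the variety $R_M^n$. The ideals $\fa_j$ pull back to a tuple $\fa_v$ of ideals in $R\langle y\rangle$. For large $M$, the fibre over $v$ of $X_\tau(\fa,m)_{t+M}\to V$ is $\Cont(\fa_v,m)_M$. Therefore the sets
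\[
V(m,h)=\{v\in V\mid\ex(\fa_v,m)\ge h\}
\]
are constructible, and
\begin{equation}\label{eqn:fibre}
\codim X_\tau(\fa,m)-r\cdot m=\inf_h\,(nt-\dim V(m,h)-h),
\end{equation}
where $h$ runs over the real numbers with $V(m,h)\neq\emptyset$.

Let $\lambda\ge-1$ be any real number greater than $\mld_x(X,\fa)$. By Theorem~\ref{thm:EM} and (\ref{eqn:fibre}), we can choose $\tau$ and a non-empty set $V_0=V(m,h_0)$ so that the number
\[
h=nt-\dim V_0-\frac{q}{\rho}-\lambda
\]
is at most $h_0$. Note that $h\le nt+1$. Apply Theorem~\ref{thm:linear}, or the remark after it, to $\fa_v$ for each $v\in V_0$. It shows that $V_0$ is covered by the finitely many sets $V(m',h)$ with
\[
\abs{m'}\le C(nt+2)\le ld.
\]
One of these sets has dimension at least $\dim V_0$. For that $m'$, the formula (\ref{eqn:fibre}) gives
\[
\codim X_\tau(\fa,m')-r\cdot m'-\frac{q}{\rho}\le\lambda.
\]
The ideal $\fm^l$ has order $ld\ge\abs{m'}$ along every arc in $X_\tau$, and hence $X_\tau(\fa,m')=X_\tau(\fa_{[l]},m')$. Thus $\mld_x(X,\fa_{[l]})\le\lambda$ by Theorem~\ref{thm:EM}.

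If $\mld_x(X,\fa)$ is finite, we let $\lambda$ tend to it. Otherwise we take $\lambda=-1$. In both cases $\mld_x(X,\fa_{[l]})\le\mld_x(X,\fa)$. The opposite inequality follows from $\fa_j\subset\fa_j+\fm^l$.
\end{proof}

\section{Contact loci in a bounded family}
This section settles Theorem~\ref{thm:linear} for ideals determined by Taylor polynomials of a given degree.

\begin{proposition}\label{prp:bounded}
Let $n$ and $D$ be positive integers. Theorem~\textup{\ref{thm:linear}} holds, with a constant that also depends on $D$, for the tuples $\fa$ such that every $\fa_j$ contains $(y_1,\ldots,y_n)^D$.
\end{proposition}

We shall describe the contact loci on a resolution, as is done in \cite{ELM04} for ideals defined over $k$. In a family, the resolution has to be toroidal over the base. Denef \cite{De16} used such resolutions in a similar way to study points over henselian valuation rings.

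\begin{theorem}[{\cite[theorem~2.1]{AK00}, \cite[theorem~1.1]{ADK13}}]\label{thm:toroidal}
Let $Y\to B$ be a dominant morphism of varieties and let $Z$ be a proper closed subset of $Y$. Then there are projective birational morphisms $W\to Y$ and $B'\to B$ from smooth varieties, simple normal crossing divisors $S\subset W$ and $S'\subset B'$, and a toroidal morphism $p\colon(W,S)\to(B',S')$ over $B$, such that $W\setminus S$ is mapped isomorphically onto an open subset of $Y\setminus Z$.
\end{theorem}

A toroidal morphism is given formally by monomials whose matrix of exponents has rank $\dim B'$. In characteristic zero, the map $T_W(-\log S)\to p^*T_{B'}(-\log S')$ is therefore surjective. We use only the consequence that its kernel $\sT$ is a subbundle of $T_W(-\log S)$. This kernel consists of the logarithmic vector fields that annihilate the functions from $B$.

We now set up the proof of the proposition. The $R$-module $R\langle y\rangle/(y)^D$ is free of finite rank, and this rank bounds the number of generators needed for any submodule. Hence each $\fa_j$ is generated by $(y)^D$ and a fixed number of polynomials in $R[y]$ of degree less than $D$. Let $B_0$ be the affine space over $k$ of the coefficients of all these polynomials, and let $\fA_j\supset(y)^D$ be the universal ideals on $\bA^n\times B_0$. Every tuple in the proposition is the specialisation $\fa_b$ of $(\fA_j)_j$ at an arc $b\in B_0(R)$.

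Fix a closed subvariety $B$ of $B_0$. Let $Y$ be the blow-up of $\bA^n\times B$ along the product of the $\fA_j$, and let $Z$ be the inverse image of $\{0\}\times B$. Theorem~\ref{thm:toroidal} provides $W$, $S=\sum_iS_i$ and a subbundle $\sT$ of rank $n$. We identify $W\setminus S$ with an open subset of $\bA^n\times B$ and write
\[
\fA_j\sO_W=\sO_W\Bigl(-\sum_i\mu_{ij}S_i\Bigr).
\]
For a local basis $\theta_1,\ldots,\theta_n$ of $\sT$, consider the regular function $\det(\theta_\alpha y_\beta)$. It is a unit outside $S$, where the $\partial/\partial y_\beta$ form a basis of $\sT$. Thus it defines a divisor $\sum_i\delta_iS_i$ on $W$. For a vector $\nu=(\nu_i)_i$ of natural numbers, put
\[
\mu(\nu)=\Bigl(\sum_i\nu_i\mu_{ij}\Bigr)_j\in\bN^e,\qquad\delta(\nu)=\sum_i\nu_i\delta_i.
\]

It is essential that the next lemma asks only for inequalities between orders. Its use of fibre dimension goes back to the proof of lower semi-continuity in \cite{EMY03}.

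\begin{lemma}\label{lem:upper}
Let $\omega$ be an arc on $W$ over $b\in B(R)$ such that $\ord_\omega S_i\ge\nu_i$ for all $i$. Then $\codim\Cont(\fa_b,\mu(\nu))\le\delta(\nu)$.
\end{lemma}

\begin{proof}
Fix $M$ greater than $\delta(\nu)$, $\abs{\mu(\nu)}$ and all $\nu_i$. Let $\Gamma$ be the closed subset of $R_M^n\times B(R_M)$ on which each $\fA_j$ has order at least $\mu(\nu)_j$. Its fibre over the truncation of $b$ is $\Cont(\fa_b,\mu(\nu))_M$. Let $\Gamma'$ be the set of points of $\Gamma$ at which the fibre of $\Gamma\to B(R_M)$ has local dimension at least $nM-\delta(\nu)$. It is closed by Chevalley's semi-continuity theorem. We shall show that the truncation of $\omega$ is mapped into $\Gamma'$.

In \'etale coordinates adapted to $S$, the conditions $\ord S_i\ge\nu_i$ on a jet in $W(R_M)$ say that certain coefficients vanish, and the equalities hold when the next coefficients do not. Hence the jets with equalities are dense amongst those with inequalities. Every jet on $W$ lifts to an arc. Since $\Gamma'$ is closed, it suffices to treat the arcs $\omega$, over any $b$, with $\ord_\omega S_i=\nu_i$ for all $i$.

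Let $w\in W$ be the centre of $\omega$ and let $\theta_1,\ldots,\theta_n$ be a basis of $\sT$ at $w$. With new variables $u=(u_1,\ldots,u_n)$, the formal flow
\[
f\mapsto\sum_{a\ge0}\frac{1}{a!}\,\omega^*\bigl((u_1\theta_1+\cdots+u_n\theta_n)^af\bigr)
\]
is a ring homomorphism $\sO_{W,w}\to R[[u]]$. It sends a function from $B$ to its value at $b$. It sends $\fA_j$ into $s^{\mu(\nu)_j}R[[u]]$, because logarithmic vector fields preserve $\fA_j\sO_W$. Let $\varphi\in R[[u]]^n$ be the image of $y$. Then $\varphi(0)=\omega^*y$, and the Jacobian matrix $J$ of $\varphi$ at $u=0$ has entries $\omega^*(\theta_\alpha y_\beta)$. In particular $\ord_s\det J=\delta(\nu)$.

Substitute $u_\alpha=\sum_{a<M}u_{\alpha a}s^a$ in $\varphi$ and reduce modulo $s^M$. We obtain a morphism
\[
\Spec k[[u_{\alpha a}]]\to\Cont(\fa_b,\mu(\nu))_M\subset R_M^n
\]
which sends the closed point to the truncation of $\omega^*y$. Its differential at the closed point is the endomorphism $J$ of $R_M^n$, which has rank $nM-\delta(\nu)$ over $k$. The restriction to a suitable linear subspace of this dimension is therefore a formal embedding. This gives the required bound on the local dimension.
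\end{proof}

For the converse, we have to exclude a proper closed subset of $B$. Choose a non-zero polynomial $F\in\sO(B)[y]$ which vanishes on the complement of $W\setminus S$ in $\bA^n\times B$. Let $B_1\subsetneq B$ be the common zero locus of its coefficients.

\begin{lemma}\label{lem:lower}
Let $b\in B(R)\setminus B_1(R)$ and suppose that $\Cont(\fa_b,m)$ has finite codimension $c$. Then for some algebraically closed extension $L$ of $k$, there is $\omega\in W(L[[s]])$ over $b$ whose orders $\nu_i=\ord_\omega S_i$ are finite and satisfy $\delta(\nu)\le c$ and $\mu(\nu)_j\ge m_j$ for all $j$.
\end{lemma}

\begin{proof}
Take a component $G$ of $\Cont(\fa_b,m)$ of codimension $c$, with truncations $G_M$. Let $L$ be an algebraic closure of the union of the function fields $k(G_M)$, and let $z\in L[[s]]^n$ be the generic point of $G$. The specialisation $F_b\in R[y]$ is non-zero. It does not vanish identically on $G$, because $G$ contains a translate of $s^MR^n$ for large $M$. Hence $F_b(z)\neq0$, and the arc $(z,b)$ lies generically in $W\setminus S$. By properness it lifts to an arc $\omega$ on $W$. The orders $\nu_i$ are finite and $\mu(\nu)_j\ge m_j$.

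Let a $k$-derivation $\partial$ of $L$ act on $L[[s]]$ coefficientwise. Then $\partial\circ\omega^*$ is a section of $\omega^*T_W$. It belongs to $\omega^*T_W(-\log S)$, because $\partial$ does not lower the order of a power series. It annihilates the functions from $B$, because $b$ has coefficients in $k$. Thus it lies in $\omega^*\sT$ at the generic point, and hence everywhere since $\sT$ is a subbundle.

It follows that $\partial z$ lies in the submodule $\Lambda$ of $L[[s]]^n$ generated by the vectors $\omega^*(\theta_\alpha y)$ for a local basis $\theta_1,\ldots,\theta_n$ of $\sT$. This submodule has colength $\delta(\nu)$. For large $M$, its image modulo $s^M$ has dimension $nM-\delta(\nu)$ over $L$. On the other hand, in characteristic zero, the vectors $\partial z$ modulo $s^M$ for all $\partial$ form an $L$-vector space whose dimension is the transcendence degree $nM-c$ of $k(G_M)$. Therefore $\delta(\nu)\le c$.
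\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prp:bounded}}]
For each closed subvariety $B$ of $B_0$, we find a constant valid for all $\fa_b$ with $b\in B(R)$, by induction on $\dim B$. An arc on $B_1$ lies on one of its irreducible components, so we may assume that $b\notin B_1(R)$.

Put $\varepsilon_i=\sum_jr_j\mu_{ij}-\delta_i$, so that $r\cdot\mu(\nu)-\delta(\nu)=\sum_i\varepsilon_i\nu_i$. The number $\varepsilon_i$ lies in the DCC set $I_+-\delta_i$. Hence there is $\varepsilon>0$, independent of $r$, such that every positive $\varepsilon_i$ is at least $\varepsilon$.

Suppose that $\ex(\fa_b,m)\ge h$. Lemma~\ref{lem:lower} provides an arc $\omega$ over $b$ with orders $\nu_i$ such that $\sum_i\varepsilon_i\nu_i\ge h$. Define
\[
\nu_i'=
\begin{cases}
\min\{\nu_i,\ru{h/\varepsilon}\}&\textrm{if $\varepsilon_i>0$},\\
0&\textrm{if $\varepsilon_i\le0$}.
\end{cases}
\]
Then $\sum_i\varepsilon_i\nu_i'\ge h$. Indeed, all the terms are non-negative. If $\nu_i'<\nu_i$ for some $i$ with $\varepsilon_i>0$, then that term alone is at least $h$. Otherwise we have only removed non-positive terms from the original sum.

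The properties of $W$, $S$, $\sT$ and the codimensions of contact loci are unaffected by the extension from $k$ to $L$. We can thus apply Lemma~\ref{lem:upper} over $L$ to $\omega$ and $\nu'$. For $m'=\mu(\nu')$, it gives $\ex(\fa_b,m')\ge\sum_i\varepsilon_i\nu_i'\ge h$. Finally, $\abs{m'}\le\ru{h/\varepsilon}\sum_{i,j}\mu_{ij}$, which is a bound of the required form.
\end{proof}

\section{Induction on the dimension}
It remains to prove Theorem~\ref{thm:linear} in general. The following lemma lets us slice a contact locus without any loss of codimension.

\begin{lemma}\label{lem:dominant}
Let $\fb$ be a tuple of ideals in $R\langle y\rangle$ and let $G$ be an irreducible component of $\Cont(\fb,m)_M$, where $M>\abs{m}$. If the constant term of $y_1$ is a non-constant function on $G$, then the projection $y_1\colon G\to R_M$ is dominant.
\end{lemma}

\begin{proof}
Let $\lambda\colon G\to k$ denote the constant term of $y_1$. A general point $z$ of $G$ is a smooth point of $G$ and lies on no other component. Since the characteristic is zero, $d\lambda$ does not vanish at $z$. Thus there is a formal curve $\gamma\colon\Spec k[[u]]\to G$ through $z$ with $\lambda(\gamma)=\lambda(z)+u$. We represent $z$ and $\gamma$ by vectors of polynomials in $s$ of degree less than $M$. Then $f(\gamma)\in s^{m_j}k[[u,s]]$ for all $f\in\fb_j$, and the first coordinate satisfies
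\[
\gamma_1\in z_1+u+su\,k[[u,s]].
\]

We may substitute any $v\in sR$ for $u$. Modulo $s^M$, this defines a morphism $v\mapsto\gamma(v)$ from the affine space $sR/s^MR$ to $\Cont(\fb,m)_M$. Its image is irreducible and contains $z$, so it lies in $G$. By the form of $\gamma_1$, the equation $\gamma_1(v)=w$ can be solved by iteration for every $w\in z_1+sR$. Hence $y_1(G)$ contains all the elements of $R_M$ with constant term $\lambda(z)$. As $z$ varies, $\lambda(z)$ takes all but finitely many values in $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:linear}}]
We argue by induction on $n$. For $n=0$, a non-empty contact locus has codimension zero and we can take $m_j'=\min\{m_j,\ru{h/\min I}\}$. Let $n\ge1$ and let $C'$ be the constant for $n-1$. Put $D=\ru{(n+1)C'}$ and let $C''$ be the constant in Proposition~\ref{prp:bounded} for $n$ and $D$. We claim that $C=\max\{D,C''\}$ has the stated property.

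Suppose that $\ex(\fa,m)\ge h$ and take a component $G$ of $\Cont(\fa,m)$ of least codimension. Let $d\in\bN$ be the greatest integer such that $G$ is contained in a translate of $s^dR^n$. It exists because such an inclusion forces $nd\le\codim G$. After a translation of $y$, we may assume that $G\subset s^dR^n$.

Let $\fb$ be the tuple obtained from $\fa$ by substituting $s^dy$ for $y$. For every $m'\in\bN^e$,
\begin{equation}\label{eqn:scale}
s^d\Cont(\fb,m')=\Cont(\fa,m')\cap s^dR^n,
\end{equation}
and multiplication by $s^d$ raises codimension by $nd$. Thus $s^{-d}G$ is a component of $\Cont(\fb,m)$ of codimension at most $r\cdot m-h-nd$. By the maximality of $d$, the constant term of some coordinate, say $y_1$, is non-constant on it.

Fix an integer $M$ greater than $\abs{m}$ and $C'(h+nd+1)$. Represent $w\in R_M$ by a polynomial of degree less than $M$, and let $\fb_w$ be the tuple of ideals in $R\langle y_2,\ldots,y_n\rangle$ obtained by setting $y_1=w$. For $\abs{m'}\le M$, the set $\Cont(\fb_w,m')_M$ is the fibre over $w$ of the projection
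\begin{equation}\label{eqn:slice}
y_1\colon\Cont(\fb,m')_M\to R_M.
\end{equation}
By Lemma~\ref{lem:dominant}, the truncation of $s^{-d}G$ dominates $R_M$. Its general fibre therefore has the same codimension in $R_M^{n-1}$ as it has in $R_M^n$. Hence $\ex(\fb_w,m)\ge h+nd$ for general $w$. The induction hypothesis gives, for each such $w$, a vector $m'$ with
\[
\ex(\fb_w,m')\ge h+nd,\qquad\abs{m'}\le C'(h+nd+1).
\]
There are finitely many possibilities for $m'$, so one of them works for a dense set of $w$. Fix this $m'$. Counting dimensions in (\ref{eqn:slice}), we obtain $\ex(\fb,m')\ge h+nd$. By (\ref{eqn:scale}), this means that
\begin{equation}\label{eqn:ball}
\codim\bigl(\Cont(\fa,m')\cap s^dR^n\bigr)\le r\cdot m'-h.
\end{equation}

If $d\le h+1$, then $\abs{m'}\le D(h+1)$, and $\ex(\fa,m')\ge h$ by (\ref{eqn:ball}). The claim holds in this case.

If $d>h+1$, then $\abs{m'}\le Dd$. Consider the tuple $\fa'$ of the ideals $\fa_j+(y)^D$. Since $(y)^D$ has order at least $Dd$ at every point of $s^dR^n$, the set in (\ref{eqn:ball}) is contained in $\Cont(\fa',m')$. Thus $\ex(\fa',m')\ge h$. Proposition~\ref{prp:bounded} supplies $m''$ with $\ex(\fa',m'')\ge h$ and $\abs{m''}\le C''(h+1)$. Because $\Cont(\fa',m'')\subset\Cont(\fa,m'')$, we also have $\ex(\fa,m'')\ge h$.
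\end{proof}

This establishes Theorem~\ref{thm:truncation}, and Theorems~\ref{thm:germ} and~\ref{thm:main} follow by Lemmas~\ref{lem:germ} and~\ref{lem:main}.

We note that the argument does not reach an arbitrary fixed variety of dimension four or more. The proof of Theorem~\ref{thm:truncation} bounds the order of $\fj$ along an arc by a multiple of the order of $\fm$, which requires the singularity to be isolated.

\end{document}
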